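\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Ahat}{\widehat{A}}

\begin{document}

\title{Non-collapsed almost Ricci-flat manifolds\\ with no Ricci-flat metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
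\maketitle

\begin{abstract}
We give a negative answer, in every dimension $n\geq 6$, to the question of whether a non-collapsed almost Ricci-flat closed manifold must carry a Ricci-flat metric. There are infinitely many counterexamples in each such dimension, and they can be chosen simply connected if $4$ divides $n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Nilmanifolds have metrics of bounded diameter and arbitrarily small curvature \cite{Gr}, but those metrics collapse. Under a lower volume bound, Cheeger's compactness theorem shows that an almost flat manifold has a flat metric. Kapovitch and Lott \cite{KL} ask whether the same holds with the Ricci tensor in place of the curvature tensor. They prove that it does for $4$-manifolds which are spin with $\Ahat\neq0$, or which have infinite fundamental group. By Anderson \cite{An1}, it also holds in all dimensions if the volume bound is strengthened to a bound on the injectivity radius. On the negative side, the almost Ricci-flat manifolds of \cite{An2} collapse. Brendle and Kapouleas \cite{BK} studied non-collapsed almost Ricci-flat metrics on a resolution of $T^4/\pm1$ and found an obstruction to perturbing them to Ricci-flat ones, but this does not exclude other Ricci-flat metrics on that manifold. As far as we know, no counterexample has been found in any dimension. We prove the following.

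\begin{theorem}\label{thm:main}
For each $n\geq6$ there are constants $v,L>0$ and infinitely many closed $n$-manifolds $M$, pairwise not homotopy equivalent, such that:
\begin{enumerate}
\item[(i)] for every $\epsilon>0$, $M$ has a metric with $|\Ric|\leq\epsilon$, $\diam\leq L$ and $\vol\geq v$;
\item[(ii)] $M$ has no metric with $\Ric\geq0$, and in particular no Ricci-flat metric.
\end{enumerate}
If $4$ divides $n$, the manifolds can be chosen to be simply connected and to have no metric of non-negative scalar curvature.
\end{theorem}

So the theorem of Kapovitch and Lott on spin manifolds does not extend to dimension $8$, and their theorem on infinite fundamental groups does not extend to dimension $6$. Condition (i) allows only finitely many manifolds in dimension $4$, by \cite{CN}.

In outline, our plan resembles the construction by Fern\'andez and Mu\~noz \cite{FM} of a non-formal simply connected symplectic $8$-manifold. One divides by a finite group with fixed points, resolves the quotient by cutting off a local model, and finds in the cohomology of the result a feature which no K\"ahler manifold has. In \cite{FM} that feature is inherited from a nilmanifold. Since we must avoid collapse, we put the twisting into the resolution instead. Along a singular torus we insert Eguchi--Hanson spaces whose axis turns according to an essential map to $S^2$. The turning creates a Ricci tensor of order one, however small the inserted spaces are. We cancel it by a correction of quadratic growth, and then remove that correction over many scales with a logarithmic cut-off.

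Several ingredients are borrowed. The linear analysis, and the role in it of quadratic terms, are due to Biquard \cite{Bi}; desingularisations with Ricci curvature pinched in integral norms were studied by Ozuch \cite{Oz}. Bundles of Eguchi--Hanson spaces with second order corrections appear in Joyce and Karigiannis \cite{JK}, and fibrewise resolutions over $S^2$ in Hertl \cite{He}. The passage from scalar curvature to special holonomy is as in Futaki \cite{Fu}, and our Hodge-theoretic obstruction is of the kind studied by Voisin \cite{Vo}.

\section{Almost Ricci-flat resolutions}\label{sec:construction}

Let $J_1,J_2,J_3$ be the standard hyperk\"ahler structure of $\CC^2$. Put $r=|x|$ and $\sigma_i=r^{-2}\langle J_ix,dx\rangle$. We identify $(\CC^2-\{0\})/\pm1$ with $(0,\infty)\times\SO(3)$ so that the $\sigma_i$ are left invariant. The flat metric is $k_0=dr^2+r^2\sum\sigma_i^2$. Right translations preserve $k_0$ and rotate the $\sigma_i$. Let $\SO(2)$ be the stabiliser of $\mathbf n=(1,0,0)\in S^2$.

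The Eguchi--Hanson metric \cite{EH} is $k=\sum(\theta^i)^2$, where
$$
\theta^0=f^{-1}dr,\quad \theta^1=rf\sigma_1,\quad \theta^2=r\sigma_2,\quad \theta^3=r\sigma_3,\qquad f=\sqrt{1-r^{-4}} .
$$
It extends from $\{r>1\}$ to a complete Ricci-flat metric on the minimal resolution $Z$ of $\CC^2/\pm1$. The exceptional sphere is $\{r=1\}=\SO(3)/\SO(2)$. Right translation by $\SO(2)$ acts on $Z$ by isometries. It rotates the parallel forms
$$
\omega_1=\theta^{01}+\theta^{23},\quad \omega_2=\theta^{02}+\theta^{31},\quad \omega_3=\theta^{03}+\theta^{12}
$$
in the same way as the $\sigma_i$.

Let $B$ be a flat torus and $\zeta\colon B\to S^2$ a smooth map. Define
$$
P=\{(y,R)\in B\times\SO(3)\mid R\mathbf n=\zeta(y)\},\qquad E_\zeta=P\times_{\SO(2)}Z .
$$
Then $\pi\colon E_\zeta\to B$ is a bundle of Eguchi--Hanson spaces. The map $[(y,R),(r,g)]\mapsto(y,r,gR^{-1})$ identifies $\{r>1\}\subset E_\zeta$ with $B\times(1,\infty)\times\SO(3)$. Hence $N_\zeta=\{r\leq r_0\}$, for any $r_0>1$, is a compact manifold with boundary $B\times\SO(3)$. To {\em resolve by $\zeta$} an orbifold containing a tube $B\times(\{|x|\leq\rho\}/\pm1)$ means to replace this tube by $N_\zeta$. The constant map $\mathbf n$ gives the usual blow-up.

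The exceptional set $D=\{r=1\}$ is $B\times S^2$, and its normal circle bundle is
$$
B\times\SO(3)\to B\times S^2,\qquad (y,g)\mapsto(y,g\zeta(y)).
$$
This is the bundle of oriented isometries from $\zeta^*TS^2$ to $TS^2$. Let $b$ be the orientation class of $S^2$ and put $c=\zeta^*b$. With the complex orientation of $Z$ and the product orientation of $D$, the Euler class of the normal bundle is therefore
\begin{equation}\label{eqn:euler}
e=2c-2b,\qquad\text{so that}\quad e^2=-8\,cb .
\end{equation}

We now define two families of manifolds. Fix, for each integer $d\geq1$, a map $\zeta_d\colon T^2\to S^2$ of degree $d$, and put $\zeta_0=\mathbf n$. Let $A=\CC^2/(\ZZ+i\ZZ)^2$, and let $K$ be the Kummer surface, that is, the blow-up of $A/\pm1$ at its $16$ singular points. All tubes below have radius $1/10$.

For the first family, let $m\geq2$ and $T^m=\RR^m/\ZZ^m$. The flat orbifold $T^m\times(A/\pm1)$ has $16$ singular tori. Resolve the first one by $\zeta_d(y_1,y_2)$ and the others by $\mathbf n$. We obtain a closed manifold $Y_d$ of dimension $m+4$. It is a $K$-bundle over $T^m$, so $\pi_1(Y_d)=\ZZ^m$.

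For the second family, consider the involution $\gamma(z_1,z_2)=(\frac12-z_1,z_2)$ of $A$. It commutes with $-1$ and permutes the fixed points of $-1$ freely, and $-\gamma$ has no fixed points. It induces an involution of $K$ which reverses the holomorphic $2$-form. The fixed set in $K$ consists of the two elliptic curves
$$
C_1=\{z_1=\tfrac14\},\qquad C_2=\{z_1=\tfrac14+\tfrac i2\}.
$$
In $A/\pm1$ these lie at distance $1/4$ from the singular set. The orbifold
$$
\widehat M=(K\times K)/(\gamma\times\gamma)
$$
is singular along the four tori $T_{ij}=C_i\times C_j$, each of which has a flat tube. Take real coordinates $(y_1,y_2)$ on $C_i$ and $(y_3,y_4)$ on $C_j$. Resolve $T_{11}$ by $\zeta_d(y_1,y_3)$ and the other three tori by $\mathbf n$, and call the resulting closed $8$-manifold $M_d$. The manifold $M_0$ is a Calabi--Yau fourfold of the type constructed by Borcea \cite{Bo}.

\begin{proposition}\label{prop:metrics}
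The manifolds $Y_d$ and $M_d\times K^l$, $l\geq0$, satisfy condition (i) of Theorem \ref{thm:main}, with constants $v,L$ independent of $d$.
\end{proposition}

\begin{proof}
For $Y_d$, keep the flat metric outside the tubes and use Lemma \ref{lem:glue} below inside them. The complement of the tubes is a connected flat manifold with boundary which depends on neither $d$ nor $\epsilon$. Every point is within distance $1/5$ of it. This bounds the volume and the diameter.

For $M_d$, we first choose a metric on $K$. In the coordinate $|x|=tr$, the metric $t^2k$ converges smoothly to the flat one on $\{1/20\leq|x|\leq1/10\}$ as $t\to0$. Interpolate on this annulus with a radial cut-off, at each of the $16$ points. The local construction is $\mathrm U(2)$-invariant. So we get $\gamma$-invariant metrics on $K$ with arbitrarily small Ricci tensor, which are flat on the complement $K^\circ$ of the $16$ resolved balls. The product metric descends to $\widehat M$ and is flat on the four tubes, where we apply Lemma \ref{lem:glue}. The image of $K^\circ\times K^\circ$ minus the tubes is again a fixed connected flat piece, and every point is within distance $1$ of it.

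On the remaining factors $K$ we use the metrics just described.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $B$ be a flat torus, $\zeta\colon B\to S^2$ a smooth map and $\rho,\epsilon>0$. Then $N_\zeta$ has a metric with $|\Ric|\leq\epsilon$ which, near the boundary, is the flat metric of $B\times(\{|x|\leq\rho\}/\pm1)$. Moreover every point is within distance $2\rho$ of the boundary.
\end{lemma}

The proof needs some linear theory. Let $m=\dim B$, and let $G_0=dY^2+k$ be the product metric on $\RR^m\times Z$. We consider tensors on $\RR^m\times Z$ which do not depend on $Y\in\RR^m$. Let $\cS_\delta$ be the Fr\'echet space of those which are smooth and satisfy $|\nabla^jh|=O(r^{\delta-j})$ for all $j$. Thus $k-k_0\in\cS_{-4}$ on $\{r\geq2\}$. A symmetric $2$-tensor has a horizontal, a mixed and a vertical part.

Let $\beta h=-\operatorname{div}h+\frac12d\tr h$ be the Bianchi operator and $\Delta_L$ the Lichnerowicz Laplacian. The linearisation of $\Ric$ at $G_0$ is \cite[1.174]{Be}
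$$
\cD h=\tfrac12\Delta_Lh-\operatorname{sym}\nabla(\beta h).
$$
Since $G_0$ is Ricci-flat, $\beta\cD=0$ and $\beta\Delta_L=\nabla^*\nabla\beta$. The operator $\Delta_L$ preserves the three parts. It acts as $\nabla^*\nabla$ on the horizontal and mixed parts, which are collections of functions and $1$-forms on $Z$.

We use the following standard facts, valid for $-2<\delta<0$ (see \cite{Ba,LM} for the Fredholm theory and \cite[\S\S1--2]{Bi} for the Eguchi--Hanson space). On functions and $1$-forms, $\nabla^*\nabla\colon\cS_\delta\to\cS_{\delta-2}$ is an isomorphism. On vertical tensors, the kernel $\cO$ of $\Delta_L\colon\cS_\delta\to\cS_{\delta-2}$ is spanned by the trace-free and divergence-free tensors
$$
o_1=\frac{(\theta^0)^2+(\theta^1)^2-(\theta^2)^2-(\theta^3)^2}{r^4},\quad
o_2=\frac{\theta^1\theta^2+\theta^0\theta^3}{r^4},\quad
o_3=\frac{\theta^1\theta^3-\theta^0\theta^2}{r^4},
$$
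and the image is the $L^2$-orthogonal complement of $\cO$.

For a trace-free symmetric $3\times3$ matrix $Q$, put
$$
H_Q=r^4\sum Q_{ij}\,\sigma_i\otimes\sigma_j=\sum Q_{ij}\,\langle J_ix,dx\rangle\otimes\langle J_jx,dx\rangle .
$$
This is a quadratic polynomial tensor on $\CC^2$. As $\sum Q_{ij}J_iJ_j=0$ and $\tr Q=0$, it is harmonic, divergence-free and trace-free for $k_0$. So it solves the linearised Ricci-flat equation of $k_0$. Let $\cQ$ be the $\SO(2)$-invariant space of those $Q$ with $Q_{22}=Q_{33}$ and $Q_{23}=0$. Fix a function $\kappa(r)$ equal to $0$ for $r\leq2$ and to $1$ for $r\geq3$.

\begin{lemma}\label{lem:linear}
Let $-2<\delta<0$, and let $F\in\cS_{\delta-2}$ be a symmetric $2$-tensor with $\beta F=0$. There are $Q\in\cQ$ and $h\in\cS_\delta$ such that
$$
\cD(\kappa H_Q+h)=F .
$$
They can be chosen to depend linearly, continuously and $\SO(2)$-equivariantly on $F$, with $Q=0$ if $F$ has no vertical part.
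\end{lemma}

\begin{proof}
From $k-k_0\in\cS_{-4}$ we get $\cD(\kappa H_Q)\in\cS_{-4}$ and $\beta(\kappa H_Q)\in\cS_{-3}$. Integrate $\langle\cD(\kappa H_Q),o_j\rangle$ by parts over $\{r\leq R\}$. As $\Delta_Lo_j=0$ and $\operatorname{div}o_j=0$, only boundary terms remain, and the one containing $\beta(\kappa H_Q)$ is $O(R^{-4})$. Now $H_Q$ and $o_j$ are asymptotically homogeneous of degrees $2$ and $-4$, and $S^3/\pm1$ has volume $\pi^2$. Therefore
\begin{align*}
\int_Z\langle\cD(\kappa H_Q),o_j\rangle
&=\lim_{R\to\infty}\frac12\int_{r=R}\big(\langle H_Q,\nabla_{\partial_r}o_j\rangle-\langle\nabla_{\partial_r}H_Q,o_j\rangle\big)\\
&=-3\pi^2\lim_{r\to\infty}r^2\langle H_Q,o_j\rangle .
\end{align*}
For $j=1,2,3$ the last limit is $2Q_{11}$, $Q_{12}$, $Q_{13}$, respectively. These are coordinates on $\cQ$. So there is exactly one $Q\in\cQ$ for which $F'=F-\cD(\kappa H_Q)$ is orthogonal to $\cO$.

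There is then exactly one $h\in\cS_\delta$, orthogonal to $\cO$, with $\frac12\Delta_Lh=F'$. Since $\beta F'=0$, we have $\nabla^*\nabla(\beta h)=0$. As $\beta h$ decays, it vanishes by the maximum principle. Hence $\cD h=F'$. The remaining assertions follow from the uniqueness of these choices and the open mapping theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:glue}]
Let $\cV$ be the vertical tangent bundle of $E_\zeta$. Choose a complement to $\cV$ which on $\{r\geq2\}$ is that of the product $B\times(1,\infty)\times\SO(3)$. For $t>0$, define
$$
\Theta_t\colon TE_\zeta\to\RR^m\oplus\cV,\qquad \xi\mapsto(t^{-1}d\pi(\xi),\xi^{\rm vert}).
$$
We look for a metric
$$
G_t=\Theta_t^*\big(dY^2+k+t\,u_1+t^2u_2\big),
$$
where $u_1\in\cS_1$ and $u_2\in\cS_2$ are families of symmetric $2$-tensors parametrised by $y\in B$. For a family, membership of $\cS_\delta$ means that the bounds hold for all $y$-derivatives too, in the trivialisations given by local sections of $P$. By continuity and equivariance, Lemma \ref{lem:linear} applies to such families.

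We first expand the Ricci tensor. Cover $B$ by finitely many such trivialisations $U\times Z$, and use the coordinates $Y=y/t$. The vertical part of $\partial/\partial y_a$ is a vector field $V_a(y)$ on $Z$. For $r\geq2$ it is an infinitesimal right translation, so $V_a\in\cS_1$. Since $\Theta_t(\partial/\partial Y_a)=(\partial/\partial Y_a,tV_a)$, we can write
$$
G_t=G_0+w,\qquad w=\sum_{j=1}^4t^jw_j(y),\qquad w_j\in\cS_j .
$$
Here $w_1=u_1+2\sum k(V_a,\cdot)\,dY_a$, and $w_2-u_2$ does not depend on $u_2$. As $G_0$ is Ricci-flat,
$$
\Ric(G_0+w)=\Phi(w)*\nabla^2w+\Psi(w)*\nabla w*\nabla w ,
$$
where $\nabla$ is the connection of $G_0$, and $\Phi,\Psi$ are universal and smooth for $|w|<1$. We have $\partial/\partial Y_a=t\,\partial/\partial y_a$. So at each point $w$, $r\nabla w$ and $r^2\nabla^2w$ are polynomials in $tr$, with uniformly bounded coefficients and no constant term. By Taylor's theorem there is $\rho_0>0$ such that, on $\{tr\leq\rho_0\}$, we have $|w|\leq1/2$ and
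\begin{equation}\label{eqn:expansion}
\Ric(G_t)=tR_1+t^2R_2+O(t^3r).
\end{equation}
The $R_j$ are families in $\cS_{j-2}$. With $\cD$ applied at fixed $y$, we have $R_1=\cD w_1$, while $R_2-\cD w_2$ depends only on $w_1$. We need three properties of this expansion.

\begin{enumerate}
\item[(a)] $R_1$ does not depend on the trivialisation. If $R_1=0$, the same holds for $R_2$. Indeed, the first non-zero coefficient is also that of $(\Theta_t^{-1})^*\Ric(G_t)$.
\item[(b)] $\beta R_1=0$, and if $R_1=0$ then $\beta R_2=0$. This is the lowest order term in $t$ of the contracted Bianchi identity for $G_t$.
\item[(c)] On $\{r\geq2\}$, replace $k$ by $k_0$ and put $u_1=u_2=0$. This gives the flat metric $t^{-2}g_B+k_0$, with coefficients $w_j^0$ say, and its Ricci tensor is zero. Subtracting the two expansions, we see that if $0<\lambda\leq4$ and $w_j-w_j^0\in\cS_{j-\lambda}$ for $j=1,2$, then $R_j\in\cS_{j-2-\lambda}$ for $j=1,2$.
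\end{enumerate}

Now we choose $u_1$ and $u_2$. Start with $u_1=u_2=0$. Then $w_1$ is of mixed type, and so is $R_1=\cD w_1$, because $\cD$ commutes with $Y\mapsto-Y$. By (c) with $\lambda=4$, $R_1\in\cS_{-5}$. By (a), (b) and Lemma \ref{lem:linear}, there is $u_1\in\cS_{-3/2}$ with $\cD u_1=-R_1$.

With this $u_1$ and with $u_2=0$, the new $R_1$ is zero. Property (c) now applies with $\lambda=5/2$, so $R_2\in\cS_{-5/2}$. By (a), (b) and Lemma \ref{lem:linear} again, there is
$$
u_2=\kappa H_Q+h,\qquad h\in\cS_{-1/2},\qquad \cD u_2=-R_2 .
$$
For these $u_1,u_2$, both coefficients in \eqref{eqn:expansion} vanish. Put $g_t=t^2G_t$ and $s=tr$. From here on $C$ denotes constants independent of $t$ and of the radii $\rho_1,\rho_2$ chosen below. We have proved that
\begin{equation}\label{eqn:inner}
|\Ric(g_t)|_{g_t}\leq Cs\qquad\text{on }\{s\leq\rho_0\}.
\end{equation}

It remains to make the metric flat near the boundary. Use the product structure of $\{r>1\}$, and regard $s$ as the radius $|x|$ in $B\times(\CC^2/\pm1)$. Let $g_0$ be the flat metric there. In these coordinates $Q$ becomes a smooth map from $B$ to the trace-free symmetric matrices. The tensor $H=H_{Q(y)}$ is quadratic in $x$. On a fixed annulus in the variable $s$, the contributions to $g_t$ of $k-k_0$, $tu_1$ and $t^2h$ are $O(t^4)$, $O(t^{5/2})$ and $O(t^{5/2})$, together with all their derivatives. Hence
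\begin{equation}\label{eqn:limit}
g_t\longrightarrow g_0+H\quad\text{smoothly on compact subsets of }\{0<s\leq\rho_0\}.
\end{equation}

Let $0<\rho_2<\rho_1<\min\{\rho,\rho_0\}$ and $\Lambda=\log(\rho_1/\rho_2)\geq1$. Fix a smooth function $\psi$ with values in $[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
$$
\chi(s)=\psi\big(\Lambda^{-1}\log(s/\rho_2)\big),\qquad \hat g=g_0+\chi H .
$$
Then $|s\chi'|+|s^2\chi''|\leq C/\Lambda$. In $\Ric(\hat g)$, the non-linear terms are $O(s^2)$, and the linear terms containing a $y$-derivative are $O(s)$. For fixed $y$, $H$ solves the linearised equation, so the other linear terms all contain $\chi'$ or $\chi''$. They are $O(1/\Lambda)$. Thus
\begin{equation}\label{eqn:outer}
|\Ric(\hat g)|\leq C(\rho_1+1/\Lambda)\qquad\text{on }\{s>0\}.
\end{equation}

Choose first $\rho_1$ small and then $\rho_2$ so small that \eqref{eqn:outer} is at most $\epsilon/2$, and that \eqref{eqn:inner} is at most $\epsilon$ on $\{s\leq\rho_1\}$. On $N_\zeta=\{s\leq\rho\}$, use $g_t$ for $s\leq\rho_2/2$ and $\hat g$ for $s\geq\rho_2$. In between, interpolate with a cut-off independent of $t$. By \eqref{eqn:limit}, the interpolated metric converges smoothly to $\hat g$ there. So $|\Ric|\leq\epsilon$ everywhere once $t$ is small.

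Finally, on radial curves in the fibres our metric is at most twice $t^2k$. Since $\int_1^rf^{-1}dr\leq r$, these curves reach the boundary in length at most $2\rho$.
\end{proof}

\begin{proposition}\label{prop:spin}
The manifold $M_d$ is simply connected and spin, and $\Ahat(M_d)=2$.
\end{proposition}

\begin{proof}
As $K\times K$ is simply connected and the involution has a fixed point, $\widehat M$ is simply connected \cite[II, Corollary 6.3]{Br}. The projection $N_\zeta\to B$ induces an isomorphism on $\pi_1$ and extends the projection of the boundary. The same is true for the tube that $N_\zeta$ replaces. So $\pi_1(M_d)=\pi_1(\widehat M)$ by van Kampen's theorem.

The holomorphic volume form of $K\times K$ is invariant under $\gamma\times\gamma$. So the complement of the tubes has an $\SU(4)$-structure, which near their boundaries is homotopic to the flat product structure. On $E_\zeta$, for $p\in\RR^3$, the fibrewise forms $\sum_i(R^{-1}p)_i\,\omega_i$ do not depend on the choice of $(y,R)\in P$. They define an $\SU(2)$-structure on $\cV$ which is asymptotic to the flat one as $r\to\infty$. Hence the $\SU(4)$-structure extends over each $N_\zeta$, and $M_d$ is spin.

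The K\"ahler manifold $M_0$ has trivial canonical bundle. Its holomorphic forms are the invariant ones on $K\times K$, which are spanned by $1$ and the volume form. So $\Ahat(M_0)=\sum(-1)^ph^{p,0}=2$. The difference $[M_d]-[M_0]$ in oriented bordism is represented by $N_\zeta\cup(-N_{\mathbf n})$, where $\zeta=\zeta_d(y_1,y_3)$. This manifold is a product with the torus of the variables $y_2,y_4$, so it bounds. Therefore $\Ahat(M_d)=2$.
\end{proof}

Cohomology has real coefficients unless we indicate otherwise.

\begin{lemma}\label{lem:cohomology}
Let $M$ be $Y_d$ or $M_d$, and let $p\colon M\to X$ be the map to the orbifold which contracts each $D_\alpha=T_\alpha\times S^2$ to the singular torus $T_\alpha$. Let $j_\alpha\colon D_\alpha\to M$ be the inclusion and $j_{\alpha*}$ the Gysin map. Then $p^*$ and the $j_{\alpha*}$ give an isomorphism
$$
H^q(X)\oplus\bigoplus_\alpha H^{q-2}(T_\alpha)\cong H^q(M).
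$$
\end{lemma}

\begin{proof}
Write $D$ and $T$ for the unions of the $D_\alpha$ and the $T_\alpha$. As $X=M\cup_DT$, there is a Mayer--Vietoris sequence
$$
\cdots\to H^q(X)\to H^q(M)\oplus H^q(T)\to H^q(D)\to\cdots .
$$
By \eqref{eqn:euler}, $j^*j_*u=u(2c-2b)$ for $u\in H^{q-2}(T)$. These classes form a complement to $H^q(T)$ in $H^q(D)$. So the sequence breaks into short exact sequences, which $j_*$ splits as claimed.
\end{proof}

We write $x_\alpha=j_{\alpha*}1$ for the class dual to $D_\alpha$. Classes coming from different tori have zero product.

\section{Non-existence of Ricci-flat metrics on the resolutions}\label{sec:obstruction}

We attach to each family a subgroup of $\ZZ$ which is a homotopy invariant. It both excludes the metrics in question and separates infinitely many members of the family.

Let $Y$ be a closed oriented manifold of dimension $m+4$ with $\pi_1(Y)=\ZZ^m$, $m\geq2$. Let $\tau$ be the product of a basis of $H^1(Y;\ZZ)$. Define $J(Y)\subset\ZZ$ to be the subgroup generated by the numbers $\int_Yz^3\eta$, where $z\in H^2(Y;\ZZ)$ satisfies $\int_Yz^2\tau=0$, and $\eta$ is a product of $m-2$ classes in $H^1(Y;\ZZ)$.

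\begin{lemma}\label{lem:splitting}
If $Y$ has a metric with $\Ric\geq0$, then $J(Y)=0$.
\end{lemma}

\begin{proof}
By the theorem of Cheeger and Gromoll \cite{CG1,CG2}, a closed manifold with $\Ric\geq0$ has a finite cover diffeomorphic to the product of a torus and a simply connected manifold. Here the cover is $T^m\times X$, with $\dim X=4$. Pull back $z$, $\tau$ and $\eta$ to it, and write $z=z'+\phi$, with $z'\in H^2(X)$ and $\phi\in H^2(T^m)$. As $\tau$ is a non-zero class in $H^m(T^m)$, the condition on $z$ says that $z'^2=0$. Also $\phi^2\eta=0$ for degree reasons. Hence $z^3\eta=0$.
\end{proof}

\begin{theorem}\label{thm:Y}
For $d\geq1$, $J(Y_d)$ is a non-zero subgroup of $d\ZZ$. In particular, $Y_d$ has no metric with $\Ric\geq0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:cohomology}, any $z\in H^2(Y_d)$ can be written as
$$
z=\phi+z',\qquad z'=a+\sum_{i=1}^{16}\mu_ix_i,\qquad \phi\in H^2(T^m),\ a\in H^2(A).
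$$
We have $ax_i=0$ and $a^3=0$. Take $\tau$ to be the orientation class of $T^m$. Then $\int z^2\tau$ is the integral of $z'^2$ over a fibre, which is $\frac12\int_Aa^2-2\sum\mu_i^2$.

Suppose that this number vanishes. Then $\int z'^2\phi\eta=0$, and as before $\phi^2\eta=0$. The class $c$ is $d\,[dy_1\wedge dy_2]$ on the first torus and is zero on the others. By \eqref{eqn:euler},
$$
\int_{Y_d}z^3\eta=\int_{Y_d}z'^3\eta=\sum_i\mu_i^3\int_{D_i}e^2\eta=-(2\mu_1)^3\,d\int_{T^m}dy_1\wedge dy_2\wedge\eta .
$$
The value of $z$ on a sphere $\{y\}\times S^2\subset D_1$ is $-2\mu_1$. So for integral $z$ and $\eta$ the result lies in $d\ZZ$. It is non-zero if $\eta=[dy_3\wedge\dots\wedge dy_m]$ and $z$ is a non-zero integral multiple of $a+x_1$, where $a$ is rational with $\int_Aa^2=4$. Lemma \ref{lem:splitting} gives the last assertion.
\end{proof}

We turn to the simply connected case. For a closed manifold $X$, each $\varphi\in H_6(X;\RR)$ defines a skew-symmetric form $(u,u')\mapsto\langle uu',\varphi\rangle$ on $H^3(X)$. Let $\cL(X)$ be the vector space of these forms. Call $q\in\cL(X)$ {\em null} if
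$$
\det(q'+sq)=\det q'\qquad\text{for all }q'\in\cL(X),\ s\in\RR .
$$
Define $I(X)\subset\ZZ$ to be the subgroup generated by the numbers $\langle uu',\varphi\rangle$, where $u,u',\varphi$ are integral and the form defined by $\varphi$ is null. If $X$ is oriented of dimension $8$, then by Poincar\'e duality $\cL(X)$ consists of the forms
$$
q_a(u,u')=\int_Xuu'a,\qquad a\in H^2(X).
$$

\begin{lemma}\label{lem:hodge}
Let $X$ be a closed simply connected spin $8$-manifold with $\Ahat(X)=\pm2$. If $X$ has a metric of non-negative scalar curvature, then every null form in $\cL(X)$ is zero.
\end{lemma}

\begin{proof}
There is a non-zero harmonic spinor, and it is parallel by the Lichnerowicz formula. So the holonomy lies in $\Spin(7)$. By \cite[Theorem 10.6.1]{Jo}, it is $\Spin(7)$, $\SU(4)$, $\mathrm{Sp}(2)$ or $\SU(2)\times\SU(2)$ according as $|\Ahat|$ is $1$, $2$, $3$ or $4$. Hence it is $\SU(4)$. Thus $X$ is K\"ahler, with K\"ahler class $\omega$ say, and $h^{p,0}=0$ for $p=1,2,3$.

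Every $a\in H^2(X)$ therefore has type $(1,1)$, and $H^3(X;\CC)=H^{2,1}\oplus H^{1,2}$. The form $q_a$ vanishes on each of these two summands, so it is determined by the Hermitian form $i\,q_a(u,\bar u')$ on $H^{2,1}$. All of $H^3$ is primitive because $b_7=0$. By the Hodge--Riemann relations, the Hermitian form of $\omega$ is definite. Diagonalise that of $a$ with respect to it, with real eigenvalues $\lambda_j$. Then
$$
\det(q_\omega+sq_a)=\det q_\omega\cdot\prod_j(1+s\lambda_j)^2 .
$$
If $q_a$ is null, this polynomial is constant. So all the $\lambda_j$ vanish and $q_a=0$.
\end{proof}

\begin{theorem}\label{thm:M}
For $d\geq1$ and $l\geq0$, $I(M_d\times K^l)$ is a non-zero subgroup of $d\ZZ$, and $M_d\times K^l$ has no metric of non-negative scalar curvature.
\end{theorem}

\begin{proof}
We begin with $l=0$. Since $H^3(K\times K)=0$, Lemma \ref{lem:cohomology} gives
$$
H^3(M_d)\cong\bigoplus_{i,j}H^1(T_{ij}),
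$$
and this decomposition is orthogonal for every $q_a$. Put $\eta_1=[dy_1\wedge dy_2]$ and $\eta_2=[dy_3\wedge dy_4]$. We have $H^2(\widehat M)=H^2(K)^\gamma\oplus H^2(K)^\gamma$. So any $a\in H^2(M_d)$ restricts to $D_{ij}$ as
$$
\lambda_{ij}\eta_1+\mu_{ij}\eta_2+\nu_{ij}e ,
$$
where $\lambda_{ij},\mu_{ij},\nu_{ij}$ are linear functions of $a$. None of the functions $\lambda_{ij},\mu_{ij}$ is zero, as one sees from an invariant K\"ahler class on $K$. By \eqref{eqn:euler}, for $u,u'\in H^1(T_{ij})$ we have
\begin{equation}\label{eqn:block}
q_a(u,u')=\int_{D_{ij}}uu'\,e\cdot a|_{D_{ij}}=-2\int_{T_{ij}}uu'\big(\lambda_{ij}\eta_1+\mu_{ij}\eta_2+4\nu_{ij}c\big).
\end{equation}
Here $c=d\,[dy_1\wedge dy_3]$ on $T_{11}$, and $c=0$ on the other tori.

For $\vartheta\in H^2(T^4)$, the determinant of the form $\int uu'\vartheta$ on $H^1(T^4)$ is a fixed non-zero multiple of $(\int\vartheta^2)^2$. Since $c^2=c\eta_1=c\eta_2=0$, we obtain
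$$
\det q_a={\rm const}\cdot\prod_{i,j}(\lambda_{ij}\mu_{ij})^2,\qquad{\rm const}\neq0 .
$$
Therefore $q_a$ is null exactly when all the $\lambda_{ij}$ and $\mu_{ij}$ vanish at $a$. In particular $q_{x_{11}}$ is null, and it is non-zero by \eqref{eqn:block}. So $I(M_d)\neq0$. By Proposition \ref{prop:spin} and Lemma \ref{lem:hodge}, $M_d$ has no metric of non-negative scalar curvature.

Now let $a,u,u'$ be integral classes on $M_d$, with $q_a$ null. Let $u_{11},u'_{11}\in H^1(T_{11})$ be the components of $u,u'$. The restrictions to $D_{11}$ are $\nu_{11}e$, $u_{11}e$ and $u'_{11}e$. Their $b$-components show that $2\nu_{11}$, $2u_{11}$ and $2u'_{11}$ are integral. Hence
$$
q_a(u,u')=-(2\nu_{11})\int_{T_{11}}(2u_{11})(2u'_{11})\,c\ \in\ d\ZZ .
$$

Next let $l\geq1$ and $N=M_d\times K^l$. All of $H^3(N;\ZZ)$ is pulled back from $M_d$, and $H_6(N;\ZZ)\to H_6(M_d;\ZZ)$ is onto. So $I(N)=I(M_d)$.

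Suppose that $N$ has a metric of non-negative scalar curvature. As $\Ahat(N)=2^{l+1}$, it has a parallel spinor and is Ricci-flat. By de Rham's theorem, $N$ is a product of irreducible simply connected manifolds $X_\alpha$. Each has $\Ahat\neq0$, hence a parallel spinor, and so its holonomy is $\SU(p)$, $\mathrm{Sp}(p)$ or $\Spin(7)$ \cite{Wa}.

Let $W\subset H^2(N)$ be the second cohomology of one of the $l$ factors $K$. By the K\"unneth formula, a class in $H^2(N)$ with square zero lies in a single $H^2(X_\alpha)$. The intersection form of $K$ has signature $(3,19)$, so the non-zero classes of square zero in $W$ form a connected set which spans $W$. Hence $W\subset H^2(X_\alpha)$ for one $\alpha$. Moreover $W$ contains a $3$-dimensional subspace on which all products vanish. This excludes three cases:
\begin{itemize}
\item holonomy $\SU(p)$ with $p\geq3$, where $h^{2,0}=0$ and $\int a^2\omega^{p-2}$ has signature $(1,b_2-1)$;
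\item holonomy $\mathrm{Sp}(p)$ with $p\geq2$, where $\operatorname{Sym}^2H^2\to H^4$ is injective \cite{Ve};
\item holonomy $\Spin(7)$, where pairing $a^2$ with the parallel $4$-form gives a definite form on $H^2$ \cite[\S10.6]{Jo}.
\end{itemize}
So $X_\alpha$ is a K3 surface and $W=H^2(X_\alpha)$.

Remove the $l$ K3 factors found in this way. What remains is a simply connected Ricci-flat spin $8$-manifold $X$ with $\Ahat(X)=\pm2$. The ring $H^*(X)$ is the quotient of $H^*(N)$ by the ideal generated by the $l$ spaces $W$. So it is isomorphic to $H^*(M_d)$, and $\cL(X)$ contains a non-zero null form. This contradicts Lemma \ref{lem:hodge}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the manifolds $Y_d$, $d\geq1$, with $m=n-4$. If $n=8+4l$, take instead the simply connected manifolds $M_d\times K^l$. Condition (i) is Proposition \ref{prop:metrics}. Condition (ii) and the statement on scalar curvature follow from Theorems \ref{thm:Y} and \ref{thm:M}. A non-zero subgroup of $\ZZ$ lies in $d\ZZ$ for only finitely many $d\geq 1$. So each homotopy type occurs only finitely often in either family.
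\end{proof}

\begin{remark}
The manifolds $Y_0=T^m\times K$ and $M_0$ have Ricci-flat metrics. By Lemma \ref{lem:cohomology} they have the same Betti numbers as $Y_d$ and $M_d$. The twisting shows up only in the cup product.

Our construction needs an essential map from a singular torus to $S^2$, and this forces $n\geq6$. It does not decide whether there are non-collapsed almost Ricci-flat manifolds of dimension $4$ or $5$ with no Ricci-flat metric.
\end{remark}

\end{document}
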